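\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathcal Z}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\bu}{\mathbf u}
\newcommand{\bA}{\mathbf A}
\newcommand{\bp}{\mathbf p}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cost}{Cost}

\begin{document}

\title[Subpolynomial growth of Sobolev norms]
{Subpolynomial growth of Sobolev norms for nonlinear Schr\"odinger equations on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nonlinear Schr\"odinger equation
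\[
i\partial_tu=(-\partial_x^2)^du+f(|u|^2)u,\qquad (t,x)\in\R\times\R,
\]
where $d\ge1$ is an integer and $f$ is a real polynomial. We prove that a solution with data in $H^s$, $s>1$, which stays bounded in $H^1$ satisfies $\|u(t)\|_{H^s}\lesssim_\epsilon\langle t\rangle^\epsilon$ for every $\epsilon>0$. This is the subpolynomial bound asked for by Bourgain, in the case of the real line. No smallness, localization or sign condition is needed, and the solution may contain solitons. As in the work of Koch--Tataru and Seong, we use frequency dependent time intervals together with an energy estimate. We lengthen these intervals to any power of the frequency by means of frequency cutoffs which move in time and avoid the solitons.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of solutions to
\begin{equation}\label{NLS}\tag{NLS}
\begin{cases}
i\partial_tu=(-\partial_x^2)^du+f(|u|^2)u,\quad (t,x)\in\R\times\R,\\
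u(0,x)=u_0(x)\in H^s(\R).
\end{cases}
\end{equation}
Here $d\geq1$ is an integer and $f$ is a real polynomial of degree $q\ge1$. After a phase rotation we may assume $f(0)=0$. The main examples are the cubic--quintic equation ($d=1$, $f(z)=-z+z^2$) and the fourth order cubic equation ($d=2$, $f(z)=\pm z$).

The flow conserves the mass $\int|u|^2dx$ and the Hamiltonian
\begin{equation}\label{ham}
\frac12\int_\R|\partial_x^du|^2+g(|u|^2)\,dx,\qquad g(z)=\int_0^zf.
\end{equation}
In general no conserved quantity controls higher Sobolev norms. Their growth measures the transfer of energy to high frequencies.

Bourgain \cite{B96} and Staffilani \cite{St} proved that for many dispersive equations this growth is at most polynomial in time. The exponents have since been improved in various settings: see \cite{B04,CKO,PTV} for compact domains, Sohinger \cite{So} for the line, and \cite{KRS} for recent bounds in higher dimensional Euclidean spaces. Bourgain proved the bound $\langle t\rangle^\epsilon$ for linear equations with smooth time dependent potentials \cite{B99}, and raised the question of subpolynomial growth for nonlinear equations \cite{B00,B04}. His question is usually posed on tori, but it has also remained open on the line.

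On the line, uniform bounds are known when the equation is integrable \cite{KT18,KVZ} and when solutions scatter \cite{Na,Do}. Ifrim and Tataru \cite{IT1} obtained global bounds for small solutions of general defocusing cubic problems; see also \cite{IMT}. For focusing cubic problems with data of size $\varepsilon$, they reached the time scale $\varepsilon^{-8}$ \cite{IT2}. To our knowledge, for general large solutions of nonintegrable equations with solitons, the previous bounds are all powers of $t$ whose exponent grows linearly with $s$.

Solitons cannot be removed by restricting to high frequencies. If $d=1$ and $f'(0)<0$, then \eqref{NLS} has solitary waves of arbitrarily small mass. The Galilean symmetry
\[
u(t,x)\mapsto e^{iNx-iN^2t}u(t,x-2Nt)
\]
places them at any frequency $N$. Hence the high frequency part of a solution, although small, need not disperse.

Our main results are the following a priori estimate and its consequence for global solutions.

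\begin{theorem}[A priori estimate]\label{main}
Let $s>1$, $\epsilon>0$ and $R>0$. There is a constant $C=C(d,f,s,\epsilon,R)$ with the following property. If $u\in C([0,T];H^1)$ solves \eqref{NLS} with $u_0\in H^s$ and $\sup_{[0,T]}\|u(t)\|_{H^1}\le R$, then
\[
\sup_{t\in[0,T]}\|u(t)\|_{H^s}\le C\big(\|u_0\|_{H^s}+(1+T)^\epsilon\big).
\]
\end{theorem}

\begin{corollary}[Subpolynomial growth]\label{cor}
Assume that $q<2d$ or that the leading coefficient of $f$ is positive. Let $u_0\in H^s$ with $s\ge d$ and $s>1$. Then the solution of \eqref{NLS} is global, and for every $\epsilon>0$,
\[
\|u(t)\|_{H^s}\le C\langle t\rangle^\epsilon,\qquad t\in\R,
\]
where $C$ depends only on $d,f,s,\epsilon$ and $\|u_0\|_{H^s}$.
\end{corollary}

\begin{remark}
The proof uses that two waves with different velocities on $\R$ meet only once. It says nothing about the torus. It also does not decide whether the norms are bounded.
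\end{remark}

Our scheme resembles that of Seong \cite{Se}, who follows Koch--Tataru \cite{KT07} and Christ--Colliander--Tao \cite{CCT}. One proves dispersive estimates only on time intervals whose length depends on the frequency, accepts a loss from summing the intervals, and closes with an energy estimate for a frequency localized quantity. In \cite{Se} the intervals are short, and the aim is to lower the regularity. Here we apply our estimates repeatedly. Bilinear estimates on intervals of length $\tau$ will imply bilinear estimates on intervals of length $N^{1/2}\tau$.

The bilinear estimates come from an interaction functional of Glimm--Morawetz type \cite{Gl,CKSTT,PV}. Its use with frequency localized density-flux identities is due to Ifrim and Tataru \cite{IT1,IT2}. The main error in these identities is the flux of mass through the edges of the frequency cutoffs. If a soliton sits on an edge, this flux is not controlled by transversal interactions.

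The new ingredient is the choice of the edges. We place them at points where a parabola touches from above the graph of
\[
a\mapsto\int(|\xi|-a)_+|\widehat u(t,\xi)|^2\,d\xi .
\]
We call such a moving point a \emph{barrier}. Near a barrier the spectral density is small at all scales. Moreover, interactions among nearby frequencies conserve mass and momentum, so those which take place away from the contact points do not move the barriers. The use of contact points is familiar from the Alexandrov maximum principle. Defining clusters by an optimization is reminiscent of Graf's construction in $n$-body scattering \cite{Gr}.

Let $\m$ bound the mass at frequencies above $N$, and let $\D$ measure the transversal interactions near frequencies of small density. Let $\D'$ be the same quantity for a slightly smaller set of frequencies, and let $\Pi_N$ be the sharp projection to $|\xi|\ge N$. We prove three estimates:
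\begin{align*}
\text{Barrier:}&&\int\Cost_J(p)\,dp&\lesssim\int_J\D\,dt,\\
\text{Bilinear:}&&\int_J\D'\,dt&\lesssim(\log N)^C\Big(\m+N^{-1}\int_J\D\,dt\Big),\\
\text{Energy:}&&\|\Pi_{KN}u(t)\|_{L^2}^2&\le\|\Pi_Nu_0\|_{L^2}^2+N^{-1/2}\m,\qquad t\le N^\kappa .
\end{align*}
Here $\Cost_J(p)$ accounts for the flux through the barrier with label $p$ and for its motion during the time interval $J$. The exponent $\kappa$ is arbitrary, and $K$ depends on $\kappa$.

\textbf{Organization of paper.} Section \ref{s2} defines the space-time quantities and the barriers. Section \ref{s3} contains the flux and interaction Morawetz estimates for fixed cutoffs. The barrier and bilinear estimates are proved in Section \ref{s4}, and the energy estimate in Section \ref{s5}. Section \ref{s6} completes the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\begin{remark}
The following heuristic, which is not used later, shows why a fixed multiplier gives only a fixed power of $N$. Let $d=1$. A soliton at frequency $N$ with bounded energy can have mass $m\approx N^{-2}$, and then $\int|u|^6dx\approx m^5$. After a quartic correction, the derivative of the mass near frequency $N$ is a sextic form with symbol of size $N^{-2}$. This controls the mass up to the time $N^2m^{-4}\approx N^{10}$, which is the rescaled form of the time $\varepsilon^{-8}$ in \cite{IT2}. To go further we use that the soliton cannot change its own mass and momentum.
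\end{remark}

\textbf{Notation.} We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. Implicit constants may depend on $d,f,R$ and on the integer $\kappa$ fixed below. The constants $C_0,C_1,L,C_*$ depend only on $d$ and $q$. Dyadic numbers are integer powers of $2$. We put $\omega(\xi)=\xi^{2d}$, $D=-i\partial_x$ and $r_0=2q+2$, and normalize the Fourier transform by $u=\int\widehat u(\xi)e^{ix\xi}d\xi$. The total variation on an interval $J$ is $\Var_J$, and $\|\psi\|_{BV}=\sup|\psi|+\Var\psi$.

\section{Function spaces and barriers}\label{s2}

In Sections \ref{s2}--\ref{s5} we fix an integer $\kappa\ge2$, a large dyadic number $N$, and a solution on $[0,T]$ with $T\le N^\kappa$ and $\sup_t\|u(t)\|_{H^1}\le R$. We set
\[
h=N^{-\kappa},\qquad\Z=h\mathbb Z,\qquad
\m=\sup_{t\in[0,T]}\|\Pi_Nu(t)\|_{L^2}^2+N^{-\kappa}.
\]
Thus $N^{-\kappa}\le\m\lesssim N^{-2}$. For $k\ge h$ let $\ell_k=\log(2+k/h)$. We write $X\lessapprox_kY$ for $X\lesssim\ell_k^CY$, and drop the subscript when the scale is clear.

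Choose an even function $0\le\chi\in C_c^\infty((-2,2))$ such that $\chi_n(\xi)=\chi((\xi-n)/h)$ satisfies
\[
\sum_{n\in\Z}\chi_n(\xi)=1,\qquad\sum_{n\in\Z}n\chi_n(\xi)=\xi .
\]
A mollified hat function has these properties. For $\psi:\Z\to\R$ let $\tilde\psi=\sum\psi(n)\chi_n$ and $P_\psi=\tilde\psi(D)$. For $A\subset\Z$ let
\[
P_A=P_{1_A},\qquad u_A=P_Au,\qquad m_n=\langle\chi_n(D)u,u\rangle,\qquad m(A)=\sum_{n\in A}m_n .
\]
Frequency intervals are always subsets of $\Z$, with length $|A|=h\,\#A$. We write $A^+$ and $3A$ for $A$ enlarged on both sides by $3h$ and by $|A|$, respectively. A dyadic interval of length $k$ is a set $[jk,(j+1)k)\cap\Z$ with $j\in\mathbb Z$ and $k\geq h$ dyadic. By the Cauchy--Schwarz inequality,
\begin{equation}\label{bern}
\|u_A\|_{L^2}^2\le m(A),\qquad\|\widehat{u_A}\|_{L^1}^2\lesssim\min\{1,|A|\,m(A)\}.
\end{equation}

Let $\beta$ be the convolution of the Fej\'er and Poisson kernels. Then $\beta$ is even, $\beta\approx\langle x\rangle^{-2}$, and $\widehat\beta$ is supported in $[-1,1]$. Put $\beta_l(x)=l\beta(lx)$ and
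\[
w_k=\sum_{h\le l\le k,\ l\text{ dyadic}}\beta_l\approx\min\{k,|x|^{-1},h^{-1}|x|^{-2}\}.
\]
Since $\beta_l*\beta_{l'}\approx\beta_{\min(l,l')}$, we have
\begin{equation}\label{w}
\|w_k\|_{L^1}\lesssim\ell_k,\quad w_{2k}\lesssim w_k,\quad w_k*w_k\lesssim\ell_kw_k,\quad w_k*\beta_l\lesssim w_k\ \ (l\ge k).
\end{equation}

\begin{definition}
For intervals $A,B$ we define
\[
\bu_A=\Big(w_{|A|}*\max_{E\subset A}|u_E|^2\Big)^{1/2},\qquad
\I(A,B)=\int_\R\bu_A^2\bu_B^2\,dx,
\]
where $E$ runs over the subintervals of $A$.
\end{definition}

\begin{lemma}\label{maj}
Let $|A|\approx k$.
\begin{enumerate}
\item If $\psi$ is supported in $A$, the kernel of $P_\psi$ is $O(\|\psi\|_{BV}w_k)$.
\item $|u_E|\lesssim\bu_A$ for every interval $E\subset A$. If $A$ is covered by $O(1)$ intervals $A_i$ with $|A_i|\gtrsim k$, then $\bu_A\lesssim\sum\bu_{A_i}$.
\item $w_k*\bu_A\lessapprox\bu_A$, and $\bu_A^2\lessapprox w_k*|u_{A'}|^2$ whenever $A'\supset A^+$.
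\item $\|\bu_A\|_{L^2}^2\lessapprox m(A^+)$ and $\|\bu_A\|_{L^\infty}^2\lessapprox\min\{1,k\,m(A)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), summation by parts shows that the $L^1$ norms of $\tilde\psi,\tilde\psi',\tilde\psi''$ are at most $C\|\psi\|_{BV}$ times $k,1,h^{-1}$, respectively. For (2), the spectrum of $u_E$ lies in an interval of length $O(k)$, so $|u_E|^2\lesssim\beta_k*|u_E|^2$. The covering property follows by splitting $E$. Part (3) follows from the Cauchy--Schwarz inequality and \eqref{w}, using (1) and $u_E=P_Eu_{A'}$ for the second bound. Part (4) follows from (3) and \eqref{bern}.
\end{proof}

Two dyadic intervals of length $k$ are \emph{separated} if their distance is at least $10k$, or if $k=h$. They form a \emph{$k$-pair at $a$} if they are separated and lie in $[a-C_1k,a+C_1k]$. We put
\[
\Phi_t(a)=\sum_k\ell_k^{C_0}\sum_{k\text{-pairs at }a}\I(A,B).
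\]
The large constants $C_0,C_1$ are fixed in Section \ref{s3}.

We call $(M,\rho)$ \emph{allowed} if $M$ is dyadic and
\[
4N\le M\le\Lambda N,\qquad100\,\m/N\le\rho\le\Lambda\m/N .
\]
The constant $\Lambda=\Lambda(d,q,\kappa)$ is fixed in Section \ref{s5}.

\begin{definition}
The set $G_t(M,\rho)$ of \emph{good frequencies} consists of all $a\in\Z$ with $|a|\ge M$ such that, at time $t$,
\begin{equation}\label{good}
m\big(\{n:\big||n|-|a|\big|\le l\}\big)\le4\rho l\qquad\text{for all }l\in\Z,\ h\le l\le|a|/2 .
\end{equation}
We define
\[
\D_{M,\rho}(t)=\sum_kk\,\ell_k^{C_0}\sum\I(A,B),
\]
where the inner sum is over all $(A,B)$ that form a $k$-pair at some point of $G_t(M,\rho)$.
\end{definition}

\begin{lemma}\label{triv}
We have $\D_{M,\rho}\lesssim(\log N)^C$. The terms with $k\lesssim h$ contribute $O(h^2)$.
\end{lemma}

\begin{proof}
Each interval belongs to $O(1)$ pairs, and $\I(A,B)\lessapprox_k\min(1,k)\,m(B^+)$ by Lemma \ref{maj}(4). If $k\ge1$, one interval of each pair lies in $\{|n|\ge4k\}$, and we take it as $B$. By the $H^1$ bound, the inner sum is therefore $\lessapprox_k\min(k,k^{-2})$. Summing in $k$ gives both claims.
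\end{proof}

We now construct the barriers. Fix an allowed $(M,\rho)$, and let $\Omega=\{a\in\Z:a\ge M\}$. For $a\in\Omega$ set
\[
F_t(a)=\sum_{|n|\ge a}m_n,\qquad U_t(a)=\sum_n(|n|-a)_+m_n,\qquad Y_t(a)=\frac{a^2}2-\frac{U_t(a)}\rho .
\]
Note that $F_t\le\m$ on $\Omega$, and that
\begin{equation}\label{slope}
\frac{Y_t(a)-Y_t(a-h)}h=a-\frac h2+\frac{F_t(a)}\rho\qquad(a>M).
\end{equation}

\begin{definition}
Let $p\ge2M$. A \emph{contact point} for $p$ at time $t$ is a minimizer of $Y_t(a)-pa$ on $\Omega$. The \emph{barrier} $a_t(p)$ is the smallest contact point. The contact points for $-p$ are the negatives of those for $p$, and $a_t(-p)=-a_t(p)$.
\end{definition}

\begin{lemma}\label{contact}
If $a$ is a contact point for $p\ge2M$ at time $t$, then $\pm a\in G_t(M,\rho)$ and
\begin{equation}\label{loc}
\big|p-a-F_t(a)/\rho\big|\le h/2 .
\end{equation}
In particular $|a-p|\le M/100$, and a given $a$ is a contact point only for $p$ in a set of measure at most $h$.
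\end{lemma}

\begin{proof}
Comparing $a$ with $a+h$ and using \eqref{slope} gives $p\le a+h/2+F_t(a)/\rho$. Hence $a\ge3M/2$, so we may also compare with $a-h$. This gives \eqref{loc}.

Let $l$ be as in \eqref{good}. If $a-2l\ge M$, minimality gives $Y_t(a+2l)+Y_t(a-2l)\geq2Y_t(a)$, that is,
\[
\sum_n\big(2l-\big||n|-a\big|\big)_+m_n\le4\rho l^2 .
\]
This implies \eqref{good}. Otherwise $l\ge M/4\ge N$, and the mass in \eqref{good} is at most $\m\le\rho l$.
\end{proof}

\section{Flux and interaction Morawetz estimates}\label{s3}

In this section all cutoffs are independent of time.

A \emph{cube} of side $k$ in $\Z^r$ is a product $\bA=A_1\times\dots\times A_r$ of dyadic intervals of length $k$. We call it \emph{wide} if $k=h$ or if $\bigcup A_j$ has diameter at least $20r_0k$. The maximal wide cubes form a partition $\mathcal W_r$ of $\Z^r$. For a cube in $\mathcal W_r$, the diameter of $\bigcup A_j$ is at most $40r_0k$, because its parent is not wide. Let $\I(\bA)$ be the sum of $\I(A_i,A_j)$ over the separated pairs of sides.

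\begin{lemma}\label{two}
Let $4\le r\le r_0$ be even, and let $\bA$ be a wide cube of side $k$. If there are $n_j\in A_j$ with $|\sum(-1)^jn_j|\le3r_0k$, then
\[
\int_\R\bu_{A_1}\cdots\bu_{A_r}\,dx\lessapprox_k\I(\bA).
\]
\end{lemma}

\begin{proof}
Order the $n_j$ as $x_1\le\dots\le x_r$. The signs $(-1)^j$ sum to zero, so
\[
x_r-x_1\le(r-2)(x_{r-1}-x_1)+3r_0k,
\]
and the same holds with $x_r-x_2$ in place of $x_{r-1}-x_1$. If $k>h$, then $x_r-x_1\ge(20r_0-2)k$, so both differences are at least $16k$. We thus have two disjoint separated pairs of sides. This is also true for $k=h$. Apply the Cauchy--Schwarz inequality to these pairs, and bound the other factors in $L^\infty$ by Lemma \ref{maj}(4).
\end{proof}

\begin{lemma}\label{flux1}
For bounded $\psi:\Z\to\R$ we can write
\[
\frac d{dt}\sum_n\psi(n)m_n=\sum_{r=4,6,\dots,r_0}\ \sum_{\bA\in\mathcal W_r}\Gamma_\bA(\psi)
\]
with the following properties. Let $\bA$ have side $k$, and let $H$ be the smallest interval containing all $A_j^+$. Then $\Gamma_\bA(\psi)=0$ if $\psi$ is affine on $H$, and in general
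\begin{equation}\label{e1}
|\Gamma_\bA(\psi)|\lessapprox_k(\Var_H\psi)\,\I(\bA).
\end{equation}
\end{lemma}

\begin{proof}
The derivative equals $2\operatorname{Im}\int f(|u|^2)u\,\overline{P_\psi u}\,dx$. After symmetrization, the part of degree $r$ is a constant multiple of
\[
\operatorname{Im}\int_{\sum(-1)^j\xi_j=0}\Big(\sum_j(-1)^j\tilde\psi(\xi_j)\Big)\,
\widehat u(\xi_1)\overline{\widehat u(\xi_2)}\cdots\widehat u(\xi_{r-1})\overline{\widehat u(\xi_r)} .
\]
Define $\Gamma_\bA(\psi)$ by replacing the $j$-th factor $u$ with $u_{A_j}$. The sum converges absolutely because $\widehat u\in L^1\cap L^2$.

If $\psi$ is affine on $H$, then $\tilde\psi$ is affine on the convex hull of the relevant frequencies, and the symbol vanishes. In general we may replace $\psi$ by $(\psi-\psi(n_0))1_H$ with $n_0\in H$. Lemma \ref{maj} then bounds $|\Gamma_\bA(\psi)|$ by $\Var_H\psi\int\prod\bu_{A_j}$, up to a power of $\ell_k$. The term vanishes unless $|\sum(-1)^jn_j|\le2rh$ for some $n_j\in A_j$, so Lemma \ref{two} applies.
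\end{proof}

For an interval $A$ we have the density-flux identity
\begin{equation}\label{df}
\partial_t|u_A|^2+\partial_xj_A=\mathcal R_A,
\end{equation}
where
\begin{align*}
j_A&=\iint\frac{\omega(\xi)-\omega(\eta)}{\xi-\eta}\,\widehat{u_A}(\xi)\overline{\widehat{u_A}(\eta)}\,e^{ix(\xi-\eta)}d\xi\,d\eta,\\
\mathcal R_A&=2\operatorname{Im}\big(\overline{u_A}\,[P_A,f(|u|^2)]u\big).
\end{align*}
The commutator appears because $f(|u|^2)$ is real.

\begin{lemma}\label{flux2}
Let $A=[a,a']$, and let $k_0$ be dyadic with $h\le k_0\le|A|/(10C_1)$. Let $W$ be bounded, with $W'\in L^1$ and spectrum in $[-k_0,k_0]$. Then
\[
\Big|\int W\mathcal R_A\,dx\Big|\lesssim\|W\|_{L^\infty}\big(\Phi_t(a)+\Phi_t(a')\big)
+\ell_{|A|}^C\,m(3A)\int(w_{k_0}*|W'|)\,\bu_{3A}^2\,dx .
\]
\end{lemma}

\begin{proof}
The part of the commutator of degree $r-1$ is a multiple of the sum over $\bA\in\mathcal W_{r-1}$ of
\[
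\mathcal T_\bA=P_A\big(u_{A_1}\overline{u_{A_2}}\cdots u_{A_{r-1}}\big)-u_{A_1}\overline{u_{A_2}}\cdots P_Au_{A_{r-1}} .
\]
Let $k$ be the side of $\bA$. We fix $C_1\ge100$ so large that there is always an interval $H$ of length at most $C_1k$ containing the $10r_0k$-neighborhoods of all $A_j$ and of $A_1-A_2+\dots+A_{r-1}$. Then $\mathcal T_\bA=0$ unless $H$ contains $a$ or $a'$. This leaves $O(1)$ cubes for each $k$. In $\mathcal T_\bA$ we may replace $P_A$ by $P_{A\cap H}$, whose kernel is $O(w_k)$.

Write $W=W_{\le k}+W_{>k}$ with $W_{\le k}=\phi(D/k)W$. Here $\phi$ is smooth, supported in $[-1,1]$, and equal to $1$ on $[-\frac12,\frac12]$.

\textbf{Low frequency part.} In $\int W_{\le k}\overline{u_A}\mathcal T_\bA$, split $u_A=\sum u_{A\cap A_r}$ over dyadic intervals $A_r$ of length $k$. A term vanishes unless $|\sum(-1)^jn_j|\le k+2rh$ for some $n_j\in A_j$. So $O(1)$ intervals $A_r\subset H$ remain. In the first term of $\mathcal T_\bA$ we move the convolution with $w_k$ onto $\bu_{A_r}$. Lemmas \ref{maj} and \ref{two} give
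\begin{equation}\label{e2}
\Big|\int W_{\le k}\overline{u_A}\,\mathcal T_\bA\,dx\Big|\lessapprox_k\|W\|_{L^\infty}\sum_{A_r}\I(\bA\times A_r).
\end{equation}
All pairs on the right are $k$-pairs at $a$ or at $a'$. We fix $C_0$ larger than the exponents of $\ell_k$ in \eqref{e1} and \eqref{e2}. Summation then gives the first term of the lemma.

\textbf{High frequency part.} We have $W_{>k}=0$ unless $k\le k_0$, and in that case $H\subset3A$. Moreover $|W_{>k}|\lesssim k^{-1}\beta_k*|W'|$. Bounding all factors of $\mathcal T_\bA$ but one in $L^\infty$, we find $|\mathcal T_\bA|\lessapprox k\,m(3A)\,\bu_{3A}$. Since $|u_A|\lesssim\bu_{3A}$, summation over $k\le k_0$ gives the second term.
\end{proof}

For dyadic $k\ge20C_1h$, let $k_0$ be the largest dyadic number not exceeding $k/(10C_1)$. Let $\sigma$ be the odd primitive of $w_{k_0}$, and define
\[
Q(A,B)=\int(\sigma*|u_A|^2)|u_B|^2dx,\qquad X(A,B)=\int(w_{k_0}*|u_A|^2)|u_B|^2dx .
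\]

\begin{lemma}[Interaction Morawetz estimate]\label{mor}
There is a dyadic $L\ge2000$ with the following property. Let $A=[a_1,a_2]$ and $B=[a_3,a_4]$ satisfy $k\le|A|,|B|\le15k$, $a_3-a_2\ge Lk$ and $|a_i|\ge1$. Then, for some $c>0$,
\[
\partial_tQ(A,B)\ge c\,kX(A,B)-C\ell_k^C\big(m(3A)+m(3B)\big)\sum_{i=1}^4\Phi_t(a_i).
\]
\end{lemma}

\begin{proof}
By \eqref{df}, $\partial_tQ$ equals
\[
\int(w_{k_0}*|u_A|^2)j_B-(w_{k_0}*j_A)|u_B|^2\,dx+\int(\sigma*|u_A|^2)\mathcal R_B-(\sigma*|u_B|^2)\mathcal R_A\,dx .
\]
Let $b=\max|a_i|$, so that $b\ge\max(1,k)$. Near $A\times A$, the symbol of $j_A-\omega'(a_2)|u_A|^2$ has size $kb^{2d-2}$ and is smooth at scale $k$. Hence
\[
\big|j_A-\omega'(a_2)|u_A|^2\big|\lesssim kb^{2d-2}\beta_k*|u_A|^2,
\]
and likewise for $B$ with $\omega'(a_3)$. Also $\omega'(a_3)-\omega'(a_2)\gtrsim Lkb^{2d-2}$. These constants depend only on $d$. By the last bound in \eqref{w}, the first integral is at least $ckX$ if $L$ is large.

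For the second integral we use Lemma \ref{flux2}. The weight $W=\sigma*|u_A|^2$ satisfies $\|W\|_{L^\infty}\lessapprox m(A)$ and $w_{k_0}*|W'|\lessapprox\bu_A^2$, and the same holds for $B$. So the second integral is
\[
\lessapprox\big(m(3A)+m(3B)\big)\Big(\sum_i\Phi_t(a_i)+\I(3A,3B)\Big).
\]
Finally, choose a dyadic $k'$ with $20k'\le a_3-a_2<40k'$. Each of $3A$ and $3B$ is covered by two dyadic intervals of length $k'$. Taking one interval from each cover gives a $k'$-pair at $a_1$. Thus $\I(3A,3B)\lesssim\Phi_t(a_1)$.
\end{proof}

The next lemma bounds the effect of moving a good endpoint.

\begin{lemma}\label{jump}
Let $a\in G_t(M,\rho)$, and let $e\in\Z$ satisfy $h\le e\le k_0\le|a|/200$. Let $E\subset[a-e,a+e]$ and $A$ be intervals. If $W$ is bounded, with $W'\in L^1$ and spectrum in $[-k_0,k_0]$, then
\[
\Big|\int Wu_E\overline{u_A}\,dx\Big|\lessapprox_{k_0}\big(\|W\|_{L^\infty}+\|W'\|_{L^1}\big)\rho e .
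\]
\end{lemma}

\begin{proof}
The part of $A$ within $20e$ of $a$ contributes $O(\|W\|_{L^\infty}\rho e)$, by \eqref{bern} and \eqref{good}. Split the rest into the sets $A_l=\{n\in A:l<|n-a|\le2l\}$, where $l=20e\cdot2^j$, $j\ge0$. The spectra of $u_E$ and $u_{A_l}$ are at distance at least $l/2$, so only $l\le2k_0$ contribute. Since $|\widehat W(\xi)|\lesssim\|W'\|_{L^1}/|\xi|$ for $\xi\ne0$, each such term is at most a constant times
\[
\|W'\|_{L^1}\,l^{-1}\|\widehat{u_E}\|_{L^1}\|\widehat{u_{A_l}}\|_{L^1}\lesssim\|W'\|_{L^1}\,l^{-1}(\rho^{1/2}e)(\rho^{1/2}l).
\]
There are $O(\ell_{k_0})$ values of $l$.
\end{proof}

\section{Bilinear estimate}\label{s4}

The goal of this section is the following estimate.

\begin{prop}[Bilinear estimate]\label{bil}
Let $C_*$ be the smallest dyadic number with $C_*\ge400C_1L$. If $(M,\rho)$ and $(C_*M,\rho/C_*)$ are allowed, then for every closed interval $J\subset[0,T]$,
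\[
\int_J\D_{C_*M,\rho/C_*}\,dt\lesssim(\log N)^C\Big(\m+N^{-1}\int_J\D_{M,\rho}\,dt\Big).
\]
\end{prop}

We use the barriers associated with $(M,\rho)$. For $|p|\ge2M$ define
\[
\Cost_J(p)=\int_J\Phi_t(a_t(p))\,dt+\rho\Var_Ja_\cdot(p).
\]
We need the following lemma, whose proof comes at the end of the section.

\begin{lemma}[Barrier estimate]\label{cost}
For allowed $(M,\rho)$,
\[
\int_{|p|\ge2M}\Cost_J(p)\,dp\lesssim\int_J\D_{M,\rho}\,dt .
\]
\end{lemma}

The right side is finite by Lemma \ref{triv}. So for almost every $p$, the $\Z$-valued path $a_t(p)$ has finitely many jumps. Its one-sided limits at any time are contact points at that time, because $Y_t$ is continuous in $t$.

\begin{proof}[Proof of Proposition \ref{bil}]
Fix a dyadic $k\ge20C_1h$. Let $\mathcal P_k$ be the set of $\bp=(p_1,\dots,p_4)$ with
\begin{gather*}
|p_i|\ge\max(2M,k),\qquad p_2-p_1,\ p_4-p_3\in[2k,13k],\\
2Lk\le p_3-p_2\le3C_1Lk .
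\end{gather*}
Put $\mu_k=\rho k$ if $k\le M/(100C_1L)$, and $\mu_k=1$ otherwise.

\textbf{Step 1. The functional along four barriers.} A \emph{configuration} for $\bp$ at time $t$ is a choice of a contact point $a_i$ for each $p_i$. Fix a Lipschitz function $\eta$ with $1_{[-1/4,1/4]}\le\eta\le1_{[-1/2,1/2]}$, and set
\[
\zeta=\prod_{i=2}^4\eta\Big(\frac{(a_i-a_1)-(p_i-p_1)}k\Big),\qquad A=[a_1,a_2],\qquad B=[a_3,a_4].
\]
If $\zeta\ne0$, then $A$ and $B$ satisfy the hypotheses of Lemma \ref{mor}. Let $A_*$ be the one farther from the origin. It lies in $\{|n|\ge\max(M,k)\}$. We claim that
\begin{equation}\label{size}
m(3A)+m(3B)\lesssim\mu_k,\qquad|Q(A,B)|\lessapprox\mu_k\,m(A_*)\lesssim\mu_k\rho k .
\end{equation}
If $k\le M/(100C_1L)$, then $3A$ and $3B$ lie within $4C_1Lk\le|a_1|/2$ of the good frequency $a_1$, and we use \eqref{good}. Otherwise $k\gtrsim N$, and we use the total mass together with $m(A_*)\le\m\lesssim\rho k$.

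Next we compare two configurations for the same $\bp$ and $t$. With $e=\max|a_i-a_i'|$, we claim that
\begin{equation}\label{lip}
|\zeta Q(A,B)-\zeta'Q(A',B')|\lessapprox\mu_k\rho e .
\end{equation}
If $e>k_0$, this follows from \eqref{size}. Let $h\le e\le k_0$, and assume without loss of generality that $\zeta\ne0$. Then $|\zeta-\zeta'|\,|Q(A,B)|\lessapprox\mu_k\rho e$ by \eqref{size}. Moreover $A'\subset3A$, $B'\subset3B$, and
\[
|u_A|^2-|u_{A'}|^2=\operatorname{Re}\big[(\pm u_{E_1}\pm u_{E_2})\overline{(u_A+u_{A'})}\big]
\]
for some intervals $E_i\subset[a_i-e,a_i+e]$. We have $|a_i|\ge k/2\geq200k_0$. So Lemma \ref{jump} with $W=\sigma*|u_B|^2$ gives $|Q(A,B)-Q(A',B)|\lessapprox\mu_k\rho e$. The same argument with $W=\sigma*|u_{A'}|^2$ replaces $B$ by $B'$. This proves \eqref{lip}.

Now take $a_i=a_t(p_i)$. For almost every $\bp$, the function $t\mapsto\zeta Q$ is piecewise $C^1$ with finitely many jumps. We use Lemma \ref{mor} between the jumps and \eqref{lip} at the jumps. Together with \eqref{size}, this gives
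\begin{equation}\label{path}
k\int_J\zeta X\,dt\lessapprox\mu_k\Big(\sum_{t\in\partial J}\zeta\,m(A_*)+\sum_{i=1}^4\Cost_J(p_i)\Big).
\end{equation}

\textbf{Step 2. Averaging.} We integrate \eqref{path} over $\mathcal P_k$ against $k^{-4}d\bp$. Fix $t$ and $n$. If $\zeta\neq0$ and $n\in A_*$, then $|a_t(p_1)-n|\lesssim k$. By Lemma \ref{contact}, this confines $p_1$ to a set of measure $O(k)$, and hence $\bp$ to a set of measure $O(k^4)$. The boundary terms therefore contribute
\[
\lesssim\sup_tF_t(\max(M,k))\lesssim\min(\m,k^{-2}).
\]
For the other terms we use Lemma \ref{cost}. We obtain
\begin{equation}\label{avg}
k\int_J\int_{\mathcal P_k}\zeta X\,\frac{d\bp}{k^4}\,dt\lessapprox_k\mu_k\Big(\min(\m,k^{-2})+k^{-1}\int_J\D_{M,\rho}\,dt\Big).
\end{equation}

\textbf{Step 3. Covering the pairs.} Fix $t$, and consider an $Lk$-pair at a point $a_*\in G_t(C_*M,\rho/C_*)$. Divide each of its intervals into $L$ dyadic pieces. By Lemma \ref{maj}(2), it suffices to treat pairs $(A_0,B_0)$ of pieces, with $A_0$ to the left of $B_0$. They have length $k$, their distance is at least $10Lk$, and they lie within $C_1Lk$ of $a_*$. For a number $\theta$ chosen below, consider the four windows
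\begin{align*}
p_1-\theta&\in\min A_0-[k,6k],&p_2-\theta&\in\max A_0+[k,6k],\\
p_3-\theta&\in\min B_0-[k,6k],&p_4-\theta&\in\max B_0+[k,6k].
\end{align*}
We claim that each window contains a set of measure at least $k$ on which
\begin{equation}\label{space}
|p|\ge\max(2M,k),\qquad|a_t(p)-(p-\theta)|\le k/8 .
\end{equation}

\textbf{Case 1.} $k\ge2M$. Take $\theta=0$ and remove $(-k,k)$ from each window. Then \eqref{space} follows from Lemma \ref{contact}.

\textbf{Case 2.} $k<2M$. By symmetry we may assume $a_*>0$. Take $\theta=F_t(a_*)/\rho$, so that $0\le\theta\le M/100$. On each window we have $|p-\theta-a_*|\le2C_1Lk$. Since $a_*\ge C_*M$, the first condition in \eqref{space} holds. Let $a=a_t(p)$ and $l=|a-a_*|$. Then $l\le a_*/2$, so the goodness of $a_*$ gives $|F_t(a)-F_t(a_*)|\le4\rho l/C_*$. By \eqref{loc},
\[
|a-(p-\theta)|\le\frac h2+\frac{4l}{C_*},\qquad l\le2C_1Lk+|a-(p-\theta)| .
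\]
Hence $|a-(p-\theta)|\le h+16C_1Lk/C_*\le k/8$, and the claim holds.

Choose each $p_i$ in its window so that \eqref{space} holds. Then $\bp\in\mathcal P_k$, $\zeta=1$, $A\supset A_0^+$ and $B\supset B_0^+$. By Lemma \ref{maj}(3) and \eqref{w}, we get $\I(A_0,B_0)\lessapprox X(A,B)$ on a set of $\bp$ of measure at least $k^4$. Each $\bp$ serves $O(1)$ pairs, because $|A|,|B|\le15k$. Thus
\begin{equation}\label{cover}
\sum_{(A_0,B_0)}\I(A_0,B_0)\lessapprox_k\int_{\mathcal P_k}\zeta X\,\frac{d\bp}{k^4}.
\end{equation}

\textbf{Step 4. Summation.} The scales in $\D_{C_*M,\rho/C_*}$ not covered by Step 3 are $O(h)$. By Lemma \ref{triv}, they contribute $O(Th^2)=O(\m)$ after integration in time. From \eqref{avg} and \eqref{cover},
\[
\int_J\D_{C_*M,\rho/C_*}\,dt\lesssim\m+\sum_k\ell_k^C\mu_k\Big(\min(\m,k^{-2})+k^{-1}\int_J\D_{M,\rho}\,dt\Big).
\]
Since $\mu_k\lesssim1$ and $h,\m\ge N^{-\kappa}$, we have $\sum_k\ell_k^C\mu_k\min(\m,k^{-2})\lesssim(\log N)^C\m$. Also
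\[
\sum_k\ell_k^C\mu_kk^{-1}\lesssim(\log N)^C(\rho+N^{-1})\lesssim(\log N)^CN^{-1}.
\]
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cost}]
A given pair is a $k$-pair at $O(k/h)$ points of $\Z$. So Lemma \ref{contact} gives
\[
\int_{|p|\ge2M}\Phi_t(a_t(p))\,dp\le h\sum_{a\in G_t(M,\rho)}\Phi_t(a)\lesssim\D_{M,\rho}(t).
\]
It remains to estimate the variation, and we may assume $p\geq2M$.

Let $\underline Y_t$ be the greatest convex minorant of $Y_t$ on $\Omega$. Its slope on $[n-h,n]$, for $n>M$, is
\[
y_t(n)=\max_{b<n}\ \min_{b'\ge n}\frac{Y_t(b')-Y_t(b)}{b'-b},\qquad b,b'\in\Omega .
\]
We have $U_t(b)-U_t(b')=\sum_n\psi_{b,b'}(n)m_n$, where
\[
\psi_{b,b'}(n)=(|n|-b)_+-(|n|-b')_+\in[0,b'-b].
\]
Therefore the difference quotients are Lipschitz in $t$, uniformly in $b,b'$. Hence $y_t(n)$ is Lipschitz in $t$. Moreover
\[
a_t(p)=M+h\,\#\{n:y_t(n)<p\}.
\]
The variation of $t\mapsto1_{\{y_t(n)<p\}}$ is at most twice the number of solutions of $y_t(n)=p$. The one-dimensional area formula now gives
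\begin{equation}\label{area}
\int_{2M}^\infty\Var_Ja_\cdot(p)\,dp\le2\int_Jh\sum_{n:\ y_t(n)\ge2M}|\partial_ty_t(n)|\,dt .
\end{equation}

At time $t$, the consecutive points $b<b'$ of $\{Y_t=\underline Y_t\}$ divide $\Omega\setminus\{M\}$ into blocks $(b,b']$. On a block, $y_t(n)$ equals the difference quotient of $Y_t$ between $b$ and $b'$. Two Lipschitz functions have the same derivative almost everywhere on the set where they agree, and there are only countably many triples $(n,b,b')$. So for almost every $t$, and every block at time $t$,
\[
\rho h\sum_{n\in(b,b']}|\partial_ty_t(n)|=\Big|\sum_n\psi_{b,b'}(n)\,\partial_tm_n\Big| .
\]

If the slope on the block is at least $2M$, then $b$ and $b'$ are contact points for this slope. Hence $\pm b,\pm b'\in G_t(M,\rho)$. The function $\psi_{b,b'}$ is affine on every interval that avoids these four points. By Lemma \ref{flux1}, only cubes whose interval $H$ contains a good frequency contribute. The separated sides of such a cube are $k$-pairs at that frequency. Since the blocks are disjoint,
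\[
\sum_{\text{blocks}}\Var_H\psi_{b,b'}\le|H|\lesssim k .
\]
Each pair belongs to $O(1)$ cubes. Therefore \eqref{e1} yields
\[
\rho h\sum_{n:\ y_t(n)\ge2M}|\partial_ty_t(n)|\lesssim\D_{M,\rho}(t)\qquad\text{for a.e. }t .
\]
Inserting this in \eqref{area} completes the proof.
\end{proof}

\section{Almost conservation of the high frequency mass}\label{s5}

We now lengthen the time intervals and deduce the energy estimate.

\begin{prop}[Energy estimate]\label{en}
For every integer $\kappa\ge2$ there are dyadic numbers $K$ and $N_*$, depending only on $d,f,R,\kappa$, with the following property. If $N\ge N_*$ is dyadic, $T\le N^\kappa$, and $\sup_{[0,T]}\|u(t)\|_{H^1}\le R$, then
\[
\sup_{[0,T]}\|\Pi_{KN}u(t)\|_{L^2}^2\le\|\Pi_Nu_0\|_{L^2}^2+N^{-1/2}\Big(\sup_{[0,T]}\|\Pi_Nu(t)\|_{L^2}^2+N^{-\kappa}\Big).
\]
\end{prop}

\begin{proof}
For $0\le j\le4\kappa$ set
\[
M_j=4C_*^jN,\qquad\rho_j=100\,C_*^{4\kappa-j}\m/N,\qquad\tau_j=N^{-\kappa+j/2}.
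\]
With $\Lambda=100C_*^{4\kappa}$, all $(M_j,\rho_j)$ are allowed. We claim that for large $N$,
\begin{equation}\label{ind}
\int_J\D_{M_j,\rho_j}\,dt\le N^{1/4}\m\qquad\text{whenever }J\subset[0,T],\ |J|\le\tau_j .
\end{equation}
For $j=0$ this follows from Lemma \ref{triv} and $\m\ge N^{-\kappa}$. Assume \eqref{ind} for some $j<4\kappa$, and let $|J|\le\tau_{j+1}$. Dividing $J$ into at most $2N^{1/2}$ intervals of length at most $\tau_j$ gives $\int_J\D_{M_j,\rho_j}\le2N^{3/4}\m$. Proposition \ref{bil} recovers this summation loss:
\[
\int_J\D_{M_{j+1},\rho_{j+1}}\,dt\le C(\log N)^C(1+2N^{-1/4})\,\m\le N^{1/4}\m .
\]
This proves \eqref{ind}.

Take $(M,\rho)=(M_{4\kappa},\rho_{4\kappa})$ and $J=[0,T]$, which is permitted since $\tau_{4\kappa}=N^\kappa$. By Lemma \ref{cost} and \eqref{ind}, there is $p\in[2M,3M]$ with
\[
\rho\Var_Ja_\cdot(p)\lesssim N^{-3/4}\m .
\]
By \eqref{loc} at the times $0$ and $t$,
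\[
F_t(a_t(p))\le F_0(a_0(p))+\rho\,|a_t(p)-a_0(p)|+\rho h\le F_0(a_0(p))+CN^{-3/4}\m .
\]
Since $M\le a_t(p)\le4M$, the left side is at least $\|\Pi_{8M}u(t)\|_{L^2}^2$. Likewise $F_0(a_0(p))\le\|\Pi_Nu_0\|_{L^2}^2$. The proposition follows with $K=32C_*^{4\kappa}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

Choose an integer $\kappa>2s$ with $s/\kappa\le\epsilon$, and let $K,N_*$ be given by Proposition \ref{en}. Let $N_1$ be the smallest dyadic number with
\[
N_1\ge N_*,\qquad N_1^\kappa\ge T,\qquad K^{2s}N_1^{-1/2}\le\tfrac12 .
\]
Then $N_1^s\lesssim(1+T)^\epsilon$, and Proposition \ref{en} applies to every dyadic $N\ge N_1$. Put
\[
\mathcal E(N)=\sup_{[0,T]}\|\Pi_Nu(t)\|_{L^2}^2,\qquad S=\sum_{N_1\le N\le N_2}N^{2s}\mathcal E(N),
\]
where $N_2<\infty$ and the sum is over dyadic $N$. We bound the terms with $N<KN_1$ by the mass, and the others by Proposition \ref{en}. This gives
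\begin{align*}
S&\le CN_1^{2s}+K^{2s}\sum_{N_1\le N\le N_2}N^{2s}\Big(\|\Pi_Nu_0\|_{L^2}^2+N^{-1/2}\mathcal E(N)+N^{-\kappa}\Big)\\
&\le C\big(N_1^{2s}+\|u_0\|_{H^s}^2\big)+\tfrac12S .
\end{align*}
Since $S$ is finite, we absorb the last term and then let $N_2\to\infty$. For $t\in[0,T]$ we conclude that
\[
\|u(t)\|_{H^s}^2\lesssim N_1^{2s}+\sum_{N\ge N_1}N^{2s}\mathcal E(N)\lesssim(1+T)^{2\epsilon}+\|u_0\|_{H^s}^2 .
\]
This proves Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor}]
Since $H^d(\R)$ is an algebra, \eqref{NLS} is locally well-posed in $H^d$, with an existence time depending only on the norm of the data. If the leading coefficient of $f$ is positive, then $g(z)\ge-Cz$ for $z\geq0$. If $q<2d$, we use instead the Gagliardo--Nirenberg inequality
\[
\int|u|^{2j+2}dx\lesssim\|\partial_x^du\|_{L^2}^{j/d}\|u\|_{L^2}^{2j+2-j/d},\qquad1\le j\le q,
\]
in which $j/d<2$. In both cases the mass and the Hamiltonian \eqref{ham} bound $\|u(t)\|_{H^d}$ uniformly in time. Hence the solution is global and Theorem \ref{main} applies. Negative times follow from the symmetry $u(t)\mapsto\overline{u(-t)}$.
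\end{proof}

\end{document}
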